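\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Density of states in the plane]{The optimal log-H\"older exponent of the density of states for Schr\"odinger operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every bounded real potential on $\R^2$, the density of states of an energy interval of length $\epsilon$ is at most $C(\log\log\frac1\epsilon)^3/\log\frac1\epsilon$. This raises the log-H\"older exponent $1/4$ of Bourgain and Klein to every number below $1$, and we show that no exponent above $1$ is possible in any dimension, in the continuum or on the lattice. On $\R^3$ we raise the exponent $1/8$ to every number below $1/4$. As an application, the integrated density of states of a random Schr\"odinger operator has the same modulus of continuity as a function of the probability distribution. The main new tool says that a real approximate solution of a Schr\"odinger equation is uniformly close to an exact solution for another bounded real potential. It makes the planar Landis theorem of Logunov, Malinnikova, Nadirashvili, and Nazarov applicable to linear combinations of eigenfunctions.
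\end{abstract}

\maketitle
\tableofcontents

\section{Introduction: Continuity of the density of states for bounded potentials}\label{sec:intro}

This article concerns the modulus of continuity of the integrated density of states (IDS) of the Schr\"odinger operator
\begin{equation}\label{eq:H}
H=-\Delta+V \quad\text{on } L^2(\R^d),
\end{equation}
when nothing is assumed about the real potential $V$ beyond boundedness. We study continuity in the energy and, for random $V$, in the probability distribution.

The second question depends on the first. Hislop and Marx \cite{HM1} proved that on $\Z^d$ the IDS is log-H\"older continuous in the single-site distribution. The logarithm in their theorem comes from the estimate
\begin{equation}\label{eq:CS}
N(E+\epsilon)-N(E-\epsilon)\le \frac{C}{\log(1/\epsilon)}
\end{equation}
of Craig and Simon \cite{CS}. In the continuum, the substitute for \eqref{eq:CS} is a theorem of Bourgain and Klein \cite{BKl}, in which $\log(1/\epsilon)$ is raised to the power $1/4$ for $d=2$ and to the power $1/8$ for $d=3$. We show that in the plane \eqref{eq:CS} holds up to a power of $\log\log(1/\epsilon)$, and that the exponent $1$ cannot be exceeded.

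\subsection{Summary of the results}

We use two hypotheses. The first is deterministic.
\begin{description}
\item[{[H1]}] The potential $V:\R^d\to\R$ is measurable, $\|V\|_\infty\le M$, and the energy satisfies $|E|\le M$, where $M\ge1$. The operator $H_L$ is the restriction of \eqref{eq:H} to $\Lambda_L=(0,L)^d$ with Dirichlet, Neumann, or periodic boundary conditions. We write $\cN_L(I)$ for the number of its eigenvalues in $I$, counted with multiplicity.
\item[{[H2]}] The potential is a random field which satisfies [H1] almost surely, and whose law is invariant under translations by $\Z^d$. Its IDS is
\begin{equation}\label{eq:IDS}
N_V(E):=\lim_{\N\ni L\to\infty}L^{-d}\,\E\,\cN_L((-\infty,E]),
\end{equation}
with Dirichlet boundary conditions. The limit exists for every $E$ by superadditivity.
\end{description}
Hypothesis [H2] covers alloy-type models with any compactly supported single-site law, and also almost periodic potentials. For $0<\epsilon\le e^{-e}$, set
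\begin{equation}\label{eq:moduli}
m_2(\epsilon):=\frac{(\log\log\frac1\epsilon)^{3}}{\log\frac1\epsilon},
\qquad
m_3(\epsilon):=\frac{(\log\log\frac1\epsilon)^{9/4}}{(\log\frac1\epsilon)^{1/4}} .
\end{equation}
Our main result collects Theorems \ref{thm:energy}, \ref{thm:law}, and \ref{thm:optimal}.

\begin{theorem}\label{thm:main}
In parts {\rm(i)} and {\rm(ii)}, let $d\in\{2,3\}$. The constant $C$ depends only on $d$ and $M$.
\begin{itemize}
\item[(i)] Assume {\rm[H1]}. For $0<\epsilon\le e^{-e}$ and $L\ge\log(1/\epsilon)$,
\[
\cN_L([E-\epsilon,E+\epsilon])\le C\,m_d(\epsilon)\,L^d .
\]
In particular, under {\rm[H2]}, $N_V(E+\epsilon)-N_V(E-\epsilon)\le C\,m_d(\epsilon)$.
\item[(ii)] Let $V,V'$ be jointly stationary potentials satisfying {\rm[H2]}, and let $0<\delta\le e^{-e}$. If $\E\int_{[0,1]^d}|V-V'|\le\delta$, then
\[
|N_V(E)-N_{V'}(E)|\le C\,m_d(\delta).
\]
\item[(iii)] Let $d\ge1$, and let $\theta$ be a positive function with $\theta(\epsilon)\to0$ as $\epsilon\to0^+$. There is a bounded ergodic potential on $\R^d$ for which, at some energy $E_*$,
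\[
\limsup_{\epsilon\to0^+}\ \frac{N_V(E_*+\epsilon)-N_V(E_*-\epsilon)}{\theta(\epsilon)/\log(1/\epsilon)}=\infty .
\]
The same is true on $\Z^d$.
\end{itemize}
\end{theorem}

\begin{remark}
Parts (i) and (iii) identify the critical log-H\"older exponent in the plane as $1$. We do not know whether the factor $(\log\log\frac1\epsilon)^3$ can be removed. It comes from the logarithm in Theorem \ref{thm:UC}, and a version of that theorem without the logarithm would give exactly \eqref{eq:CS}. We make no claim of optimality for $d=3$. Part (iii) concerns general ergodic potentials, and not alloy-type models with a fixed single-site profile.
\end{remark}

Section \ref{sec:appl} contains the following applications.
\begin{enumerate}
\item For alloy-type models on $\R^2$ and $\R^3$, the IDS has modulus $m_d$ as a function of the single-site law in the weak-$^*$ topology (Corollary \ref{cor:alloy}). The law may be Bernoulli, and the single-site profile may change sign.
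\item On a square of side $L$, an interval of length $\exp(-CL\log^{3/2}L)$ contains $O(L\log^{3/2}L)$ eigenvalues (Corollary \ref{cor:cluster}).
\item If $u$ is supported in a disc of radius $R$, then $\|u\|_\infty\le\exp(CR\log^{3/2}R)\|Hu\|_\infty$ (Corollary \ref{cor:apriori}).
\end{enumerate}

\subsection{Previous work on continuity in the energy and in the distribution}

We begin with the \emph{energy}. The bound \eqref{eq:CS} holds for bounded ergodic potentials on $\Z^d$ \cite{CS}. For $d=1$ it is known to be optimal, by examples of Craig \cite{Cr} and of Kr\"uger and Gan \cite{KG}. When the single-site law is H\"older continuous, Wegner estimates give H\"older continuity of the IDS; see Combes, Hislop, and Klopp \cite{CHK}. These arguments use the regularity of the law and do not apply under [H1] or [H2].

For general bounded potentials on $\R^d$, Bourgain and Klein \cite{BKl} obtained the log-H\"older exponents $1$, $1/4$, and $1/8$ in dimensions $1$, $2$, and $3$. Klein and Tsang \cite{KT} extended their method to singular potentials. To our knowledge, the exponents $1/4$ and $1/8$ have not been improved in the literature.

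Continuity in the \emph{distribution} was studied by Hislop and Marx on the lattice \cite{HM1}, in the continuum \cite{HM2}, and for deterministic potentials on graphs \cite{HM3}. Shamis \cite{Sh} and Kachkovskiy (see the account in \cite{HM2}) showed that the density of states measure is Lipschitz in the law when tested against Lipschitz functions. Passing from the measure to the IDS requires a modulus of continuity in the energy, so in the continuum this step has been limited by the exponents of \cite{BKl}.

The proof in \cite{BKl} rests on \emph{quantitative unique continuation}. Bourgain and Kenig \cite{BKe} showed that a bounded solution cannot decay faster than $\exp(-CR^{4/3}\log R)$ over a distance $R$. Their Carleman method tolerates a source term, but it does not distinguish real from complex potentials, and for complex potentials the power $4/3$ is sharp by Meshkov's example \cite{Me}. For real potentials in the plane, Logunov, Malinnikova, Nadirashvili, and Nazarov \cite{LMNN} replaced $4/3$ by $1$, following work of Kenig, Silvestre, and Wang \cite{KSW} on potentials of one sign. The proof in \cite{LMNN} uses the nodal set of an exact solution. A linear combination of eigenfunctions solves the equation only approximately, and an arbitrarily small source term can change its nodal set completely. This is the obstacle that we remove.

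\subsection{Outline of the paper}

We keep the counting scheme of Bourgain and Klein. If a short interval contains many eigenvalues, some combination $u$ of the eigenfunctions is very small near every point of a grid, and this contradicts unique continuation. We change two ingredients.

The main one is the \emph{correction lemma} (Lemma \ref{lem:correction}): if $|\Delta u|\le A|u|+\epsilon$, then there is a real $v$ with $|v-u|\le C\epsilon$ and $|\Delta v|\le A'|v|$. Its constants depend neither on $\epsilon$ nor on the size of the domain, so estimates for exact solutions pass to approximate ones. The other is the \emph{smallness lemma} (Lemma \ref{lem:small}), which gains a factor $2^{-J}$ from $O(J^{d-1})$ linear conditions with constants independent of $J$. It replaces the local approximation by harmonic polynomials in \cite{BKl}, and it alone accounts for the improvement in $d=3$.

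Section \ref{sec:prelim} collects the preliminaries. Section \ref{sec:energy} proves part (i) of Theorem \ref{thm:main} assuming the correction lemma, which is proved in Section \ref{sec:correction}. Section \ref{sec:appl} contains part (ii) and the applications, and Section \ref{sec:optimal} contains part (iii). The smallness lemma is proved in Appendix \ref{sec:appendix}.

\section{Spectral windows and unique continuation}\label{sec:prelim}

We write $\T_L=(\R/L\Z)^d$ and identify functions on $\T_L$ with periodic functions on $\R^d$. Let $\cW$ denote the class of \emph{real} functions $u$ such that $u$ and its distributional Laplacian are bounded. Such functions are $C^1$ and lie in $W^{2,p}_{\rm loc}$ for all $p<\infty$. Inequalities involving $\Delta u$ are meant almost everywhere. The letters $C,c$ denote positive constants which may change from line to line, and which never depend on $L$, $R$, $J$, or $\epsilon$.

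\subsection{Eigenfunction bounds}

Let $(\psi_i)$ be an orthonormal basis of real eigenfunctions of $H_L$, with eigenvalues $E_i$.

\begin{lemma}\label{lem:kernel}
Assume {\rm[H1]} and $L\ge1$. There is $C=C(d,M)$ such that
\begin{equation}\label{eq:kernel}
\sum_{E_i\le M+1}\psi_i(x)^2\le C\qquad\text{for all }x\in\Lambda_L.
\end{equation}
Consequently $\cN_L((-\infty,M+1])\le CL^d$, and $\|u\|_\infty\le C\|u\|_2$ for every $u$ in the span of these eigenfunctions.
\end{lemma}

\begin{proof}
The sum is at most $e^{M+1}e^{-H_L}(x,x)$. By the Trotter formula, $e^{-H_L}(x,x)$ is at most $e^M$ times the free heat kernel at time one, which is bounded uniformly in $L\ge1$. The two consequences follow by integration and by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Unique continuation for exact solutions}

Define
\begin{equation}\label{eq:Phi}
\Phi_2(R):=R\log^{3/2}R,\qquad \Phi_d(R):=R^{4/3}\log R\quad(d\ge3).
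\end{equation}
The following is \cite[Theorem 1.2]{LMNN} for $d=2$ and \cite[Lemma 3.10]{BKe} for $d\ge3$, in the special case of a solution on all of $\R^d$.

\begin{theorem}\label{thm:UC}
For each $d\ge2$ there are constants $C,R_0$ with the following property. Let $v\in\cW$ solve $\Delta v=Wv$ on $\R^d$, where $W$ is real and measurable with $|W|\le1$. Suppose that $|v(0)|=\|v\|_\infty=1$. Then
\[
\sup_{B(x,1)}|v|\ge\exp(-C\,\Phi_d(|x|))\qquad\text{whenever }|x|\ge R_0 .
\]
\end{theorem}

A real function with $|\Delta v|\le|v|$ solves such an equation: take $W=\Delta v/v$ where $v\ne0$, and $W=0$ elsewhere.

\subsection{Smallness from finitely many linear conditions}

\begin{lemma}[Smallness lemma]\label{lem:small}
Let $d\ge2$ and $A\ge1$. There are $r\in(0,\frac12]$ and $C$, depending only on $d$ and $A$, with the following property. Let $u\in\cW$ satisfy $|u|\le1$ and $|\Delta u|\le A|u|+\epsilon$ on $\R^d$. Let $y\in\R^d$ and $J\ge1$, and suppose that
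\begin{equation}\label{eq:conditions}
\int_{S^{d-1}}u(y+r\vartheta)\,Y(\vartheta)\,d\vartheta=0
\quad\text{for all spherical harmonics $Y$ of degree less than $J$}.
\end{equation}
Then $\|u\|_{L^2(B(y,r))}\le C(2^{-J}+\epsilon)$.
\end{lemma}

Note that \eqref{eq:conditions} consists of at most $CJ^{d-1}$ real linear conditions on $u$. The proof is a weighted estimate of Carleman type, and is given in Appendix \ref{sec:appendix}.

\section{Quantitative continuity of the density of states in the energy}\label{sec:energy}

We state the eigenvalue count first with a free length scale $R$, and then in the form of Theorem \ref{thm:main}(i).

\begin{theorem}\label{thm:count}
Assume {\rm[H1]} and $d\ge2$. There are constants $B,C\ge1$, depending only on $d$ and $M$, such that
\begin{equation}\label{eq:count}
\cN_L([E-\epsilon,E+\epsilon])\le C\,\Phi_d(R)^{d-1}\Big(\frac LR\Big)^d
\end{equation}
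whenever $L\ge R\ge4$ and $0<\epsilon\le\exp(-B\,\Phi_d(R))$.
\end{theorem}

\begin{theorem}\label{thm:energy}
Assume {\rm[H1]} and $d\in\{2,3\}$. For $0<\epsilon\le e^{-e}$ and $L\ge\log(1/\epsilon)$,
\[
\cN_L([E-\epsilon,E+\epsilon])\le C(d,M)\,m_d(\epsilon)\,L^d .
\]
\end{theorem}

The key step is the following lemma, whose proof is deferred to Section \ref{sec:correction}.

\begin{lemma}[Correction lemma]\label{lem:correction}
Let $d\ge1$ and $A\ge1$. There are constants $A'$ and $C_*$, depending only on $d$ and $A$, with the following property. Let $L\ge4$ and $\epsilon>0$, and let $u\in\cW$ be a function on $\T_L$ with
\[
|\Delta u|\le A|u|+\epsilon .
\]
Then there is a function $v\in\cW$ on $\T_L$ such that
\[
\|v-u\|_\infty\le C_*\epsilon\qquad\text{and}\qquad|\Delta v|\le A'|v| .
\]
\end{lemma}

It extends Theorem \ref{thm:UC} to approximate solutions.

\begin{prop}\label{prop:UC}
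Let $d\ge2$, $A\ge1$, and $0<r\le\frac12$. There is $C_1=C_1(d,A,r)$ with the following property. Let $L,R\ge4$, and let $\Gamma\subset\T_L$ be a finite set such that every point of $\T_L$ lies within distance $R$ of $\Gamma$. If $\epsilon>0$ and $u\in\cW$ is a function on $\T_L$ with $\|u\|_\infty=1$ and $|\Delta u|\le A|u|+\epsilon$, then
\begin{equation}\label{eq:UCapprox}
\epsilon+\max_{y\in\Gamma}\|u\|_{L^2(B(y,r))}\ge\exp(-C_1\Phi_d(R)).
\end{equation}
\end{prop}

\begin{proof}
We may assume $C_*\epsilon\le\frac12$, since otherwise \eqref{eq:UCapprox} holds for large $C_1$. Let $v$ be given by Lemma \ref{lem:correction}, and regard $v$ and $\Gamma$ as periodic objects in $\R^d$. The function $|v|$ attains its maximum at a point $x_*$, and $|v(x_*)|\ge\frac12$. Choose $y\in\Gamma$ within distance $R$ of $x_*+2Re_1$. Then $R\le|y-x_*|\le3R$.

Put $k=\max\{\sqrt{A'},\,2/r,\,R_0\}$. The function $z\mapsto v(x_*+z/k)/v(x_*)$ satisfies the hypotheses of Theorem \ref{thm:UC}. Applying that theorem at $z=k(y-x_*)$ gives
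\[
\sup_{B(y,r/2)}|v|\ge\tfrac12\exp(-C\Phi_d(3kR))\ge\exp(-C'\Phi_d(R)).
\]
On the other hand, the local boundedness estimate for $\Delta v=Wv$ with $|W|\le A'$ \cite[Theorem 8.17]{GT} gives
\[
\sup_{B(y,r/2)}|v|\le C\|v\|_{L^2(B(y,r))}\le C\big(\|u\|_{L^2(B(y,r))}+\epsilon\big).
\]
Since $\Phi_d(R)\ge1$, the last constant can be absorbed into $C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
1. It suffices to treat periodic boundary conditions. Indeed, extend $V$ to $\T_{2L}$ by even reflections in the coordinate hyperplanes. Odd reflection maps Dirichlet eigenfunctions on $\Lambda_L$ injectively to eigenfunctions on $\T_{2L}$ with the same eigenvalues. Even reflection does the same for Neumann eigenfunctions.

\smallskip\noindent
2. Let $\cF$ be the real span of the $\psi_i$ with $|E_i-E|\le\epsilon$. Set $A=2M$, and take $r$ from Lemma \ref{lem:small} and $C_1$ from Proposition \ref{prop:UC}. Let $\Gamma\subset\T_L$ be the cubic grid with $\lceil\sqrt d\,L/R\rceil$ points per side. Every point lies within distance $R$ of $\Gamma$, and $|\Gamma|\le C(L/R)^d$.

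Put $J=\lceil B\Phi_d(R)\rceil$, where $B\ge1$ will be fixed in step 4. Let $\cF_0$ be the subspace of those $u\in\cF$ which satisfy \eqref{eq:conditions} at every $y\in\Gamma$. Then
\[
\dim\cF\le\dim\cF_0+CJ^{d-1}(L/R)^d .
\]
Thus \eqref{eq:count} follows once we show that $\dim\cF_0<(L/R)^d$. Suppose, to the contrary, that $\dim\cF_0\ge(L/R)^d$.

\smallskip\noindent
3. As in \cite{BKl}, we choose an element of $\cF_0$ whose supremum is large compared with its $L^2$ norm. Let $(u_j)$ be an orthonormal basis of $\cF_0$. The mean of $\sum_ju_j^2$ over $\T_L$ is at least $R^{-d}$, so $\sum_ju_j(x_0)^2\ge R^{-d}$ at some point $x_0$. The function $u=\sum_ju_j(x_0)u_j$ satisfies $u(x_0)=\|u\|_2^2\ge R^{-d/2}\|u\|_2$. After normalization,
\[
u\in\cF_0,\qquad\|u\|_\infty=1,\qquad\|u\|_2\le R^{d/2}.
\]
The function $f=(H_L-E)u$ also lies in $\cF$, and $\|f\|_2\le\epsilon\|u\|_2$. By Lemma \ref{lem:kernel}, $\|f\|_\infty\le\epsilon_1:=C\epsilon R^{d/2}$. Since $\Delta u=(V-E)u-f$, we have $u\in\cW$ and
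\[
|\Delta u|\le A|u|+\epsilon_1 .
\]

\smallskip\noindent
4. Lemma \ref{lem:small} gives $\|u\|_{L^2(B(y,r))}\le C(2^{-J}+\epsilon_1)$ for every $y\in\Gamma$. Together with Proposition \ref{prop:UC}, this yields
\[
\exp(-C_1\Phi_d(R))\le C\big(2^{-J}+\epsilon R^{d/2}\big)\le C\,2^{-B\Phi_d(R)}\big(1+R^{d/2}\big),
\]
where $C$ and $C_1$ do not depend on $B$. Since $\Phi_d(R)\ge R\ge4$, this is false for a sufficiently large $B=B(d,M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Write $\ell=\log(1/\epsilon)$. For $\ell$ in a bounded range the claim follows from Lemma \ref{lem:kernel}, so we assume that $\ell$ is large. Set
\[
R=\frac{\ell}{B\log^{3/2}\ell}\quad(d=2),\qquad R=\Big(\frac{\ell}{B\log\ell}\Big)^{3/4}\quad(d=3).
\]
Then $4\le R\le\ell\le L$ and $B\Phi_d(R)\le\ell$, so Theorem \ref{thm:count} applies. Finally,
\[
\frac{\Phi_2(R)}{R^2}\le\frac{C\log^3\ell}{\ell},\qquad
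\frac{\Phi_3(R)^2}{R^3}\le\frac{C\log^{9/4}\ell}{\ell^{1/4}} .\qedhere
\]
\end{proof}

\section{Proof of the correction lemma}\label{sec:correction}

The inequality $|\Delta v|\le A'|v|$ is hard to achieve only where $v$ is small. We therefore look for a function $v$ which is harmonic on $\{|v|<\tau\}$, for a fixed threshold $\tau$. Such a function can be found by a fixed point argument, provided that the set where $u$ is small is porous at some small scale. We first create this porosity by a random perturbation. That step is a form of quantitative transversality, in the spirit of Donaldson \cite{Do}.

To keep the constants independent of $L$, we use the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}. It concerns finitely many events of probability at most $p$, each of which is independent of the family of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of the events occurs.

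Partition $\T_L$ into cubes $Q_j$ of side $a=L/\lfloor L\rfloor\in[1,2)$, with centers $z_j$. Given $n\in\N$, divide each $Q_j$ into $n^d$ cubes of side $h=a/n$, which we call \emph{cells}.

\begin{lemma}[Porosity]\label{lem:porous}
There is $C_0=C_0(d)$ with the following property. For every $\kappa\ge1$ there is $n_0=n_0(d,\kappa)$ such that, for $n\ge n_0$, $L\ge4$, and every continuous $u:\T_L\to\R$, there is $b\in C^\infty(\T_L;\R)$ with $|b|+|\Delta b|\le C_0$ for which the set
\[
S=\{x\in\T_L:\ |u(x)+b(x)|\le3\kappa h^2\}
\]
satisfies $|q\setminus S|\ge\frac14|q|$ for every cell $q$.
\end{lemma}

\begin{proof}
1. Fix $\phi\in C_c^\infty((-2,2)^d)$ with $\phi=1$ on $[-1,1]^d$. Let $(\alpha_j,\beta_j)\in\R\times\R^d$ be independent and uniformly distributed on $[-1,1]^{d+1}$, and set
\[
b(x)=\sum_j\phi(x-z_j)\big(\alpha_j+\beta_j\cdot(x-z_j)\big).
\]
The supports of the summands have bounded overlap, so $|b|+|\Delta b|\le C_0(d)$ for every realization. Write $\tau=\kappa h^2$, and call a cell $q$ \emph{flat} if $|q\cap S|>\frac34|q|$.

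\smallskip\noindent
2. Fix a cell $q\subset Q_j$, and condition on all $(\alpha_i,\beta_i)$ with $i\ne j$. On $q$, the function $u+b$ is then a fixed function plus $\alpha_j+\beta_j\cdot(x-z_j)$.

Suppose that two values of $(\alpha_j,\beta_j)$ both make $q$ flat, and let $g$ be the difference of the two affine functions. Then $|g|\le6\tau$ on a subset of $q$ of measure at least $h^d/2$. If $\nabla g\neq 0$, this subset lies in a slab of width $12\tau/|\nabla g|$, and such a slab meets $q$ in measure at most $Ch^{d-1}\tau/|\nabla g|$. Hence $|\nabla g|\le C\tau/h$. It follows that $|g|\le C\tau$ at the center of $q$.

The map which sends $(\alpha_j,\beta_j)$ to the value and gradient of the affine function at the center of $q$ preserves Lebesgue measure. Therefore
\[
\mathbb P(q\text{ is flat})\le C\tau\,(\tau/h)^d=C\kappa^{d+1}h^{d+2}.
\]

\smallskip\noindent
3. Let $\mathcal A_j$ be the event that $Q_j$ contains a flat cell. There are $n^d\le(2/h)^d$ cells in $Q_j$, so
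\[
\mathbb P(\mathcal A_j)\le C\kappa^{d+1}h^2\le4C\kappa^{d+1}n^{-2}.
\]
The event $\mathcal A_j$ depends only on the variables $(\alpha_i,\beta_i)$ with $|z_i-z_j|_\infty<3$. It is therefore independent of the family of all but at most $12^d$ of the other events. For $n\ge n_0(d,\kappa)$, the local lemma provides a realization with no flat cell.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:correction}]
1. Dividing $u$ by $\epsilon$, we may assume that $\epsilon=1$. Let $G$ be the convolution kernel of $(1-\Delta)^{-1}$ on $\R^d$. It is positive and radially decreasing, and it has integral one. Choose $c_0=c_0(d)\in(0,1)$ with $G(x)\ge4c_0$ for $|x|\le\sqrt d$, and set
\[
C_2=A+(A+1)C_0+1,\qquad\kappa=C_2/c_0 .
\]
Fix $n=n(d,A)\ge n_0(d,\kappa)$ so large that $12\kappa n^{-2}\le1$. Then
\[
\tau:=\kappa h^2\quad\text{satisfies}\quad\kappa n^{-2}\le\tau\le\tfrac13 .
\]
Take $b$ and $S$ from Lemma \ref{lem:porous}, and put $u_1=u+b$, so that $S=\{|u_1|\le3\tau\}$. By the choice of $C_2$,
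\begin{equation}\label{eq:u1}
|\Delta u_1|\le A|u_1|+C_2\quad\text{on }\T_L,\qquad|\Delta u_1|\le C_2\quad\text{on }S.
\end{equation}

\smallskip\noindent
2. Consider the operator $P=(1-h^2\Delta)^{-1}$ on $\T_L$. Its kernel is the periodization of $h^{-d}G((x-y)/h)$. Thus $P$ preserves positivity, $P1=1$, and the kernel is at least $4c_0h^{-d}$ when $x$ and $y$ lie in the same cell. Every cell has a part of measure at least $h^d/4$ outside $S$. Consequently,
\begin{equation}\label{eq:contraction}
P\mathbf 1_S\le1-c_0\quad\text{on }\T_L .
\end{equation}

\smallskip\noindent
3. Let $\chi:\R\to[0,1]$ be continuous, with $\chi(s)=1$ for $|s|\le\tau$ and $\chi(s)=0$ for $|s|\ge2\tau$. On the closed convex set $\mathcal K=\{w\in C(\T_L;\R):\|w\|_\infty\le\tau\}$, define
\[
Tw=P\big[\chi(u_1+w)\,(h^2\Delta u_1+w)\big].
\]
For $w\in\mathcal K$, the factor $\chi(u_1+w)$ vanishes outside $S$. By \eqref{eq:u1}, \eqref{eq:contraction}, and the identity $C_2h^2=c_0\tau$,
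\[
|Tw|\le(C_2h^2+\tau)\,P\mathbf 1_S\le(1+c_0)(1-c_0)\,\tau\le\tau .
\]
So $T$ maps $\mathcal K$ into itself. It is continuous, and its range is relatively compact because $P:L^\infty(\T_L)\to C(\T_L)$ is compact. By Schauder's theorem, $T$ has a fixed point $w\in\mathcal K$. This function lies in $\cW$ and satisfies
\begin{equation}\label{eq:fixed}
w-h^2\Delta w=\chi(u_1+w)\,(h^2\Delta u_1+w).
\end{equation}

\smallskip\noindent
4. Put $v=u_1+w$. Then $\|v-u\|_\infty\le C_0+1=:C_*$, and \eqref{eq:fixed} can be rewritten as
\[
\Delta v=\big(1-\chi(v)\big)\big(\Delta u_1+h^{-2}w\big).
\]
Where $|v|\le\tau$, the right side vanishes. Where $|v|>\tau$, we have $|u_1|\le2|v|$ and $h^{-2}|w|\le\kappa$, so \eqref{eq:u1} gives
\[
|\Delta v|\le2A|v|+C_2+\kappa\le\Big(2A+\frac{C_2+\kappa}{\tau}\Big)|v| .
\]
Since $\tau\ge\kappa n^{-2}$, the last constant is bounded in terms of $d$ and $A$.
\end{proof}

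\section{Applications}\label{sec:appl}

\subsection{Continuity of the density of states in the probability distribution}

The next theorem combines Theorem \ref{thm:energy} with a Lipschitz estimate for smooth test functions. That estimate is of the kind found in \cite{Sh,HM2}, and we include its short proof.

\begin{theorem}\label{thm:law}
Let $d\in\{2,3\}$, and let $V,V'$ be jointly stationary potentials satisfying {\rm[H2]}. If $0<\delta\le e^{-e}$ and $\E\int_{[0,1]^d}|V-V'|\le\delta$, then for $|E|\le M$,
\[
|N_V(E)-N_{V'}(E)|\le C(d,M)\,m_d(\delta).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:kernel} we may assume that $\eta:=\sqrt\delta\le e^{-e}$. Let $f$ be smooth and nonincreasing, with $f=1$ on $(-\infty,E]$, $f=0$ on $[E+\eta,\infty)$, and $|f'|\le2/\eta$.

For $0\le t\le1$, let $H_L(t)$ be the Dirichlet operator with potential $V+t(V'-V)$. This potential satisfies [H1]. By Rellich's theorem, the eigenvalues $E_i(t)$ and eigenfunctions $\psi_i(t)$ can be chosen analytic in $t$. The Feynman--Hellmann formula and \eqref{eq:kernel} give
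\[
\Big|\frac d{dt}\Tr f(H_L(t))\Big|
=\Big|\sum_if'(E_i(t))\int_{\Lambda_L}(V'-V)\,\psi_i(t)^2\Big|
\le\frac C\eta\int_{\Lambda_L}|V-V'| .
\]
Denote by $\cN_L$ and $\cN_L'$ the counting functions for $V$ and $V'$. Then
\[
\cN_L'((-\infty,E])\le\Tr f(H_L(1))
\le\cN_L((-\infty,E])+\cN_L([E,E+\eta])+\frac C\eta\int_{\Lambda_L}|V-V'| .
\]
Take expectations, divide by $L^d$, and let $L\to\infty$. By Theorem \ref{thm:energy},
\[
N_{V'}(E)-N_V(E)\le C\,m_d(\sqrt\delta)+C\sqrt\delta\le C\,m_d(\delta).
\]
Exchanging $V$ and $V'$ completes the proof.
\end{proof}

Consider now the alloy-type potential
\begin{equation}\label{eq:alloy}
V_\omega(x)=V_0(x)+\sum_{j\in\Z^d}\omega_j\,\varphi(x-j).
\end{equation}
Here $V_0$ is bounded, real, and $\Z^d$-periodic, and $\varphi$ is bounded, real, and compactly supported. The $\omega_j$ are independent with common law $\nu$ on $[-1,1]$, and we write $N_\nu$ for the IDS. As in \cite{HM1}, we metrize the weak-$^*$ topology by
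\[
d_w(\mu,\nu)=\sup\Big\{\Big|\int f\,d\mu-\int f\,d\nu\Big|:\ \|f\|_\infty+\operatorname{Lip}(f)\le1\Big\}.
\]

\begin{corollary}\label{cor:alloy}
Let $d\in\{2,3\}$ and $E_0>0$. There is $C=C(d,E_0,V_0,\varphi)$ such that, for all probability measures $\mu,\nu$ on $[-1,1]$ with $0<d_w(\mu,\nu)\le e^{-e}$,
\[
\sup_{|E|\le E_0}|N_\mu(E)-N_\nu(E)|\le C\,m_d\big(d_w(\mu,\nu)\big).
\]
\end{corollary}

\begin{proof}
By Kantorovich--Rubinstein duality, there is a coupling $(\omega_0,\omega_0')$ of $\mu$ and $\nu$ with $\E|\omega_0-\omega_0'|\le2d_w(\mu,\nu)$. Use an independent copy of it at each site. Then
\[
\E\int_{[0,1]^d}|V_\omega-V_{\omega'}|\le2\|\varphi\|_1\,d_w(\mu,\nu).
\]
For small $d_w(\mu,\nu)$ the claim follows from Theorem \ref{thm:law}, and otherwise from Lemma \ref{lem:kernel}.
\end{proof}

\subsection{Eigenvalue clusters and an a priori estimate in the plane}

Taking $R=L$ in Theorem \ref{thm:count} gives a bound on nearly degenerate eigenvalues.

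\begin{corollary}\label{cor:cluster}
Assume {\rm[H1]}, $d=2$, and $L\ge4$. Then $H_L$ has at most $CL\log^{3/2}L$ eigenvalues within distance $\exp(-BL\log^{3/2}L)$ of $E$.
\end{corollary}

Lemma \ref{lem:quasimodes} below shows that $cL$ eigenvalues can lie within distance $Ce^{-cL}$ of one energy. The next corollary has the form of a Carleman estimate, but with a power of $R$ that depends on $V$ being real.

\begin{corollary}\label{cor:apriori}
Let $V$ be real on $\R^2$ with $|V|\le M$. If $R\ge4$ and $u\in\cW$ is supported in $B(0,R)$, then
\[
\|u\|_\infty\le\exp\big(C(M)\,R\log^{3/2}R\big)\,\|(-\Delta+V)u\|_\infty .
\]
\end{corollary}

\begin{proof}
Normalize $\|u\|_\infty=1$, and regard $u$ as a function on $\T_{4R}$. It vanishes on the ball of radius $\frac12$ about $y=2Re_1$, and every point of the torus is within distance $4R$ of $y$. Apply Proposition \ref{prop:UC} with $\Gamma=\{y\}$ and any $\epsilon>\|(-\Delta+V)u\|_\infty$.
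\end{proof}

\section{Optimality of the exponent}\label{sec:optimal}

In this section $d\ge1$ is arbitrary, and we treat the continuum and the lattice together. On $\Z^d$ the operator is $H=\Delta+V$, where $(\Delta\psi)(x)=\sum_{|y-x|=1}\psi(y)$, and $N_V$ is defined by \eqref{eq:IDS} using restrictions to boxes. Put $E_*=1$ on $\R^d$ and $E_*=0$ on $\Z^d$.

\begin{theorem}\label{thm:optimal}
Let $\theta$ be a positive function with $\theta(\epsilon)\to0$ as $\epsilon\to0^+$. On $\R^d$, and also on $\Z^d$, there is an ergodic potential with $|V|\le64d$ such that
\[
\limsup_{\epsilon\to0^+}\ \frac{N_V(E_*+\epsilon)-N_V(E_*-\epsilon)}{\theta(\epsilon)/\log(1/\epsilon)}=\infty .
\]
\end{theorem}

Taking $V'=V+2\epsilon$ shows that the modulus in Theorem \ref{thm:law} cannot be $o(1/\log\frac1\delta)$ either. The examples are built from two classical operators with highly degenerate eigenvalues: the harmonic oscillator and the Wannier--Stark ladder.

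\begin{lemma}\label{lem:quasimodes}
There are $c,C>0$, depending only on $d$, such that the following holds for infinitely many $R\in\N$. There are a potential $W_R$ on the cube $[-8R,8R]^d$, with $|W_R|\le64d$, and a space $\mathcal G_R$ of test functions with $\dim\mathcal G_R\ge cR^{d-1}$. Whenever $V=W_R$ on this cube and $\psi\in\mathcal G_R$, both $\psi$ and $H\psi$ are supported in the cube, and
\[
\|(H-E_*)\psi\|_2\le Ce^{-R}\|\psi\|_2 .
\]
\end{lemma}

\begin{proof}
1. On $\R^d$, take $R=2k+d$ with $k\in\N$, and $W_R(x)=|x|^2/R^2$. The oscillator $-\Delta+|x|^2/R^2$ has the eigenvalue $1$ with multiplicity $\binom{k+d-1}{d-1}\ge cR^{d-1}$. A real normalized element $\psi$ of this eigenspace satisfies Agmon's identity
\[
\int|\nabla(e^{|x|}\psi)|^2+\int\Big(\frac{|x|^2}{R^2}-2\Big)e^{2|x|}\psi^2=0 .
\]
The bracket is at least $2$ for $|x|\ge2R$, and at least $-2$ everywhere. Hence
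\[
\int|\nabla(e^{|x|}\psi)|^2+2\int_{|x|\ge2R}e^{2|x|}\psi^2\le2e^{4R}.
\]
So $\psi$ and $\nabla\psi$ have $L^2$ norm at most $3e^{-R}$ on $\{|x|\ge3R\}$. We obtain $\mathcal G_R$ by multiplying the eigenspace by a smooth cutoff which equals $1$ on $B(0,3R)$ and is supported in $B(0,4R)$.

\smallskip\noindent
2. On $\Z^d$, take $W_R(x)=(x_1+\dots+x_d)/R$. For $x\in\Z$, let
\[
\xi(x)=\frac1{2\pi}\int_0^{2\pi}e^{-ixt-2iR\sin t}\,dt .
\]
Integration by parts gives $\xi(x+1)+\xi(x-1)+(x/R)\xi(x)=0$. The translates of $\xi$ are orthonormal, because its Fourier transform has modulus one. Shifting the contour by $\pm i$ gives $|\xi(x)|\le e^{3R-|x|}$.

Consider the functions $\prod_i\xi(x_i-j_i)$ with $|j_i|\le R$ and $\sum_ij_i=0$. There are at least $(R/d)^{d-1}$ of them. They are orthonormal and are annihilated by $\Delta+(x_1+\dots+x_d)/R$. A unit vector in their span has norm at most $CR^{d/2}e^{-3R}\le Ce^{-R}$ on $\{|x|_\infty\ge7R\}$. We obtain $\mathcal G_R$ by truncating the span to $\{|x|_\infty\le7R\}$.
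\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
Let $q_j=3^{-d}2^{-j-1}$ for $j\ge1$. Choose an increasing sequence $R_j$ from Lemma \ref{lem:quasimodes} such that $\epsilon_j:=2Ce^{-R_j}$, with $C$ as in that lemma, satisfies
\[
\theta(\epsilon_j)\le q_j/j,\qquad\log(1/\epsilon_j)\ge R_j/2 .
\]
Put $a_j=16R_j$. Mark each pair $(j,z)\in\N\times\Z^d$ independently with probability $q_ja_j^{-d}$. To a marked pair we attach the closed cube of side $a_j$ centered at $z$, and call $j$ its level.

Keep a marked cube of level $j$ if it meets no other marked cube of level at least $j$. The expected number of such other cubes is at most $\sum_{i\ge j}(3a_i)^dq_ia_i^{-d}\le\frac12$. So each marked cube is kept with probability at least $\frac12$, and the kept cubes are pairwise disjoint.

On each kept cube of level $j$, let $V$ be the corresponding translate of $W_{R_j}$. Elsewhere let $V=0$. This potential is a factor of an independent, identically distributed field, and so it is ergodic.

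Take the direct sum of the translates of $\mathcal G_{R_j}$ over the kept cubes of level $j$ contained in $\Lambda_L$. Since the cubes are disjoint, $\|(H_L-E_*)\psi\|_2\le\frac12\epsilon_j\|\psi\|_2$ on this space. By the spectral theorem, its dimension is a lower bound for $\cN_L((E_*-\epsilon_j,E_*+\epsilon_j])$. Taking expectations and letting $L\to\infty$, we find
\[
N_V(E_*+\epsilon_j)-N_V(E_*-\epsilon_j)\ge\frac{q_j}{2a_j^d}\,cR_j^{d-1}
\ge\frac{c'q_j}{\log(1/\epsilon_j)}\ge c'j\,\frac{\theta(\epsilon_j)}{\log(1/\epsilon_j)} .\qedhere
\]
\end{proof}

\appendix
\section{Proof of the smallness lemma (Lemma \ref{lem:small})}\label{sec:appendix}

\begin{proof}
1. We may take $y=0$. Choose $\rho\in(0,1]$ with $2^d\rho^2A\le\frac12$, and put $r=\rho/2$. Define the nondecreasing weight $\omega$ and the associated norm by
\[
\omega(s)=\Big(\frac{\max\{s,r\}}r\Big)^J,\qquad
\|f\|_\omega^2=\int_{B(0,\rho)}\frac{f(x)^2}{\omega(|x|)^2}\,dx .
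\]
We claim that \eqref{eq:conditions} implies
\begin{equation}\label{eq:weighted}
\|u\|_\omega\le C\,2^{-J}+2^d\rho^2\|\Delta u\|_\omega .
\end{equation}
This proves the lemma. Indeed, $\omega\ge1$ gives $\|\Delta u\|_\omega\le A\|u\|_\omega+C\epsilon$, and the term with $\|u\|_\omega$ is absorbed by the choice of $\rho$. Moreover $\omega=1$ on $[0,r]$, so $\|u\|_{L^2(B(0,r))}\le\|u\|_\omega$.

\smallskip\noindent
2. Fix a real orthonormal basis of spherical harmonics. For an element $Y$ of degree $k$, let $u_Y(s)$ and $g_Y(s)$ be the coefficients of $u(s\,\cdot)$ and $\Delta u(s\,\cdot)$. Put
\[
G_Y^2=\int_0^\rho\frac{g_Y(t)^2}{\omega(t)^2}\,t^{d-1}\,dt,\qquad\text{so that}\qquad\sum_YG_Y^2=\|\Delta u\|_\omega^2 .
\]
Green's identity on $B(0,\sigma)$, applied to $u$ and the harmonic polynomial $|x|^kY(x/|x|)$, reads
\[
\sigma^{2k+d-1}\frac d{d\sigma}\big(\sigma^{-k}u_Y(\sigma)\big)=\int_0^\sigma t^{k+d-1}g_Y(t)\,dt .
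\]
By the Cauchy--Schwarz inequality, the right side has modulus at most $G_Y\,\omega(\sigma)\,\sigma^{k+d/2}$.

Set $s_0=r$ if $k<J$, and $s_0=\rho$ if $k\ge J$. Integrating from $s_0$ to $s\in(0,\rho]$, we obtain
\begin{equation}\label{eq:mode}
u_Y(s)=\Big(\frac s{s_0}\Big)^ku_Y(s_0)+e_Y(s),\qquad
|e_Y(s)|\le G_Y\Big|\int_{s_0}^s\Big(\frac s\sigma\Big)^k\omega(\sigma)\,\sigma^{1-d/2}\,d\sigma\Big| .
\end{equation}

\smallskip\noindent
3. For every $\sigma$ between $s$ and $s_0$ we have $(s/\sigma)^k\omega(\sigma)\le\omega(s)$. There are three cases.
\begin{itemize}
\item If $k\ge J$, then $s\le\sigma$ and $\omega(\sigma)/\omega(s)\le(\sigma/s)^J\le(\sigma/s)^k$.
\item If $k<J$ and $s\le\sigma\le r$, then $\omega(\sigma)=\omega(s)=1$ and $s/\sigma\le1$.
\item If $k<J$ and $r\le\sigma\le s$, then $\omega(\sigma)/\omega(s)=(\sigma/s)^J\le(\sigma/s)^k$.
\end{itemize}
In all cases $\sigma\ge s/2$. Since $d\ge2$, it follows that $|e_Y(s)|\le G_Y\,\omega(s)\,\rho\,(s/2)^{1-d/2}$, and hence
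\[
\sum_Y\int_0^\rho\frac{e_Y(s)^2}{\omega(s)^2}\,s^{d-1}\,ds\le2^{d-3}\rho^4\,\|\Delta u\|_\omega^2 .
\]

\smallskip\noindent
4. The first term in \eqref{eq:mode} vanishes for $k<J$, by \eqref{eq:conditions}. For $k\ge J$ we have $(s/\rho)^k\le2^{-J}(s/r)^J\le2^{-J}\omega(s)$. So the square of the $\|\cdot\|_\omega$ norm of the sum of these terms is at most
\[
4^{-J}\rho^d\sum_Yu_Y(\rho)^2=4^{-J}\rho^d\int_{S^{d-1}}u(\rho\vartheta)^2\,d\vartheta\le C\,4^{-J}.
\]
Steps 3 and 4 and the triangle inequality give \eqref{eq:weighted}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon, J.~H.~Spencer, \emph{The Probabilistic Method}, 3rd edition, Wiley, Hoboken, NJ, 2008.

\bibitem{BKe} J.~Bourgain, C.~E.~Kenig, \emph{On localization in the continuous Anderson--Bernoulli model in higher dimension}, Invent.\ Math. \textbf{161} (2005), 389--426.

\bibitem{BKl} J.~Bourgain, A.~Klein, \emph{Bounds on the density of states for Schr\"odinger operators}, Invent.\ Math. \textbf{194} (2013), 41--72.

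\bibitem{CHK} J.-M.~Combes, P.~D.~Hislop, F.~Klopp, \emph{An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators}, Duke Math.\ J. \textbf{140} (2007), 469--498.

\bibitem{Cr} W.~Craig, \emph{Pure point spectrum for discrete almost periodic Schr\"odinger operators}, Comm.\ Math.\ Phys. \textbf{88} (1983), 113--131.

\bibitem{CS} W.~Craig, B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm.\ Math.\ Phys. \textbf{90} (1983), 207--218.

\bibitem{Do} S.~K.~Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J.\ Differential Geom. \textbf{44} (1996), 666--705.

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd edition, Springer, Berlin, 1983.

\bibitem{HM1} P.~D.~Hislop, C.~A.~Marx, \emph{Dependence of the density of states on the probability distribution for discrete random Schr\"odinger operators}, arXiv:1804.02444.

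\bibitem{HM2} P.~D.~Hislop, C.~A.~Marx, \emph{Dependence of the density of states on the probability distribution -- part II: Schr\"odinger operators on $\R^d$ and non-compactly supported probability measures}, arXiv:1904.01118.

\bibitem{HM3} P.~D.~Hislop, C.~A.~Marx, \emph{Dependence of the density of states outer measure on the potential for deterministic Schr\"odinger operators on graphs with applications to ergodic and random models}, J.\ Funct.\ Anal. \textbf{281} (2021), 109186.

\bibitem{KSW} C.~Kenig, L.~Silvestre, J.-N.~Wang, \emph{On Landis' conjecture in the plane}, Comm.\ Partial Differential Equations \textbf{40} (2015), 766--789.

\bibitem{KT} A.~Klein, C.~S.~S.~Tsang, \emph{Local behavior of solutions of the stationary Schr\"odinger equation with singular potentials and bounds on the density of states of Schr\"odinger operators}, Comm.\ Partial Differential Equations \textbf{41} (2016), 1040--1055.

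\bibitem{KG} H.~Kr\"uger, Z.~Gan, \emph{Optimality of log H\"older continuity of the integrated density of states}, Math.\ Nachr. \textbf{284} (2011), 1919--1923.

\bibitem{LMNN} A.~Logunov, E.~Malinnikova, N.~Nadirashvili, F.~Nazarov, \emph{The Landis conjecture on exponential decay}, Invent.\ Math. (2025); arXiv:2007.07034.

\bibitem{Me} V.~Z.~Meshkov, \emph{On the possible rate of decay at infinity of solutions of second order partial differential equations}, Math.\ USSR-Sb. \textbf{72} (1992), 343--361.

\bibitem{Sh} M.~Shamis, \emph{On the continuity of the integrated density of states in the disorder}, Int.\ Math.\ Res.\ Not.\ IMRN (2021).

\end{thebibliography}

\end{document}
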